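\documentclass{amsart}
\usepackage[letterpaper, margin=1.3in]{geometry}
\usepackage{amssymb}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fj}{\mathfrak{j}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\sff}{\mathsf{f}}
\newcommand{\tX}{\widetilde{X}}
\newcommand{\tJ}{\widetilde{J}}
\newcommand{\tN}{\widetilde{N}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\ep}{\epsilon}
\DeclareMathOperator{\crit}{crit}
\DeclareMathOperator{\Res}{Res}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
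\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}
\title[Open/closed correspondence for compact Calabi-Yau 3-folds]{Open/closed correspondence for compact Calabi-Yau 3-folds via Lagrangian fillings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Mayr's open/closed correspondence for Lagrangians in compact Calabi-Yau 3-folds that bound suitable Lagrangians in the total space of a degeneration. The disk potential is determined by the closed genus-zero Gromov-Witten invariants of this Calabi-Yau 4-fold. No torus action or real structure is needed. There are two applications:
\begin{itemize}
\item For every Lagrangian sphere in the double surface of a Tyurin degeneration, we express the disk potential of the associated vanishing cycle through closed invariants. For toric complete intersections this gives an explicit mirror formula, including the dependence on the open modulus.
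\item For all coprime $a,b\ge1$ we construct a Lagrangian lens space $L(a+b,1)$ in the quintic 3-fold. We compute its disk invariants in all classes with non-zero boundary, and identify their generating function with an Abel-Jacobi integral on the mirror quintic. For $a=b=1$ the result is Walcher's series.
\end{itemize}
\end{abstract}
\maketitle

\section{Introduction}

Mayr \cite{Mayr} and Lerche-Mayr \cite{LM} proposed that the disk amplitudes of a brane in a Calabi-Yau 3-fold $X$ are closed genus-zero amplitudes of a Calabi-Yau 4-fold $\tX$. Liu-Yu \cite{LY} proved this \emph{open/closed correspondence} for outer Aganagic-Vafa branes in toric Calabi-Yau 3-folds, where both sides are defined by torus localization.

For compact $X$, Alim et al.\ \cite{AHJ} and Aganagic-Beem \cite{AB} predicted that the superpotential of a brane is the superpotential of a 4-form flux on a non-compact 4-fold. In \cite{AHJ} this 4-fold is fibered over a disk with general fiber $X$. These predictions come from periods of the mirror, and they leave open which Lagrangians are being counted. The disk invariants of compact Calabi-Yau 3-folds that have been computed are those of real loci, predicted by Walcher \cite{Wal} and obtained in \cite{PSW,PZ}. Aleshkin-Liu \cite{AL} rewrote the series of the real quintic as a central charge of a gauged linear sigma model. For other Lagrangians, the only mirror theorem known to us is Haney's \cite{Han}, which assumes the existence of a negative cyclic open-closed map.

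In this paper we prove the correspondence in the compact setting. The flux is the class of a Lagrangian $T\subset\tX$, and the brane is its boundary.

\subsection{Main result: open/closed correspondence}
Let $\pi:\tX\to\Delta$ be a \emph{Tyurin degeneration}. Thus $\pi$ is a proper map from a K\"ahler 4-fold with trivial canonical bundle to a disk. Its only singular fiber is $\pi^{-1}(0)=Y_1+Y_2$, with two smooth components meeting transversally in a K3 surface $D$. Put $Y=[Y_1]$. Let $\Lambda\subset D$ be a Lagrangian sphere, oriented so that $p:=\int_\Lambda Y\ge0$.

The points that flow into $\Lambda$ form a Lagrangian disk bundle $T\subset\tX$. Its boundary is a Lagrangian $L$ in a nearby fiber $X$. It is the lens space $L(p,1)$ if $p>0$, and $S^1\times S^2$ if $p=0$. The 4-fold of \cite{LY} has the same shape, with $D=\bC^2$ and $L\cong S^1\times\bR^2$.

Let
\[
W(x)=\sum_\beta N^L_\beta\,Q^\beta e^{x(\partial\beta)},\qquad x\in H^1(L),
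\]
be Fukaya's \emph{disk potential} of $L$ \cite{F2}. Let $\tN_\alpha$ be the virtual number of rational curves in $\tX$ of class $\alpha$ that meet $T$. When $Y\cdot\alpha\neq0$, this is the ordinary one-point Gromov-Witten invariant $\langle[T]\rangle_{0,1,\alpha}$. The \emph{flux potential} is
\begin{equation}\label{eq:PhiTyurin}
\Phi(x)=\frac p2x^2+\sum_{\alpha\ne0}(-1)^{Y\cdot\alpha}\,\tN_\alpha\,Q^\alpha e^{(Y\cdot\alpha)x}.
\end{equation}
We compare open and closed classes in $H_2(\tX,T;\bZ)=H_2(\tX;\bZ)/\bZ[\Lambda]$.

A series that is a nondegenerate quadratic form modulo $Q$ has a unique critical point that vanishes modulo $Q$. We write $\crit$ for its value there. Identities involving $W$ are meant modulo terms of area at least $E$, for every $E>0$ and every choice of the perturbations that define $W$.

\begin{theorem}[Open/closed correspondence]\label{thm:Tyurin}
Let $X,L,\tX$ be as above.
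\begin{enumerate}
\item If $p>0$, then $W=-\crit\Phi$.
\item If $p=0$, there is a change of open coordinate $\varphi(x)=x+\sum_{\omega(\beta)>0}\varphi_\beta Q^\beta e^{(Y\cdot\beta)x}$ with $W(\varphi(x))=-\Phi(x)$. Hence, in a suitable open coordinate,
\[
N^L_\beta=(-1)^{Y\cdot\beta+1}\sum_{\alpha\mapsto\beta}\tN_\alpha .
\]
\end{enumerate}
\end{theorem}

The change of coordinate in (2) plays the role of the framing in the toric case.

\subsection{The basic example: lens spaces in the quintic}
Write $(x)_n=(x+1)\cdots(x+n)$. The holomorphic period and the mirror map of the quintic are
\[
I_0(z)=\sum_{n\ge0}\frac{(5n)!}{n!^5}z^n,\qquad Q=ze^{g(z)},\qquad g(z)=\frac5{I_0(z)}\sum_{n\ge1}\frac{(5n)!}{n!^5}z^n\sum_{j=n+1}^{5n}\frac1j .
\]
Let $\check X_z$ be a smooth compactification of the mirror quintic $\{\sum y_i=1,\ \prod y_i=z\}\subset(\bC^*)^5$. It carries the holomorphic form $\Omega_z=\Res\frac{d\log y_1\cdots d\log y_4}{1-\sum y_i}$. For coprime $a,b\ge1$ put $p=a+b$ and
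\begin{equation}\label{eq:U}
\cU(\xi)=[\ep^1]\sum_{m,n\ge0}c_{m,n}(\ep)\,z^{(bm+an)/p}\,\frac{e^{(p\ep+m-n)\xi}}{p\ep+m-n},\qquad
c_{m,n}(\ep)=\frac{((3a-2b)\ep)_{3m+2n}}{(a\ep)_m^3\,(-b\ep)_n^2}.
\end{equation}
Then $\cU=\frac p2\xi^2+O(z^{1/p})$. Braces $\{\cdot\}$ will mean that the integer powers of $z$ are deleted.

\begin{theorem}[Open mirror symmetry]\label{thm:quintic}
The quintic 3-fold contains an embedded Lagrangian $L_{a,b}\cong L(p,1)$ with the following properties. Let $N_k$ be its disk invariant in the class whose area is $k/p$ times that of a line. This class has non-zero boundary exactly when $p\nmid k$.
\begin{enumerate}
\item We have
\[
\sum_{p\nmid k}N_kQ^{k/p}=-\frac{\{\crit\cU\}}{I_0(z)}.
\]
\item This series converges for small $|z|$. There are algebraic $1$-cycles $C_z\subset\check X_z$ and $3$-chains $\Gamma_z$, both with rational coefficients, such that $\partial\Gamma_z=C_z$ and
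\[
\frac1{2\pi i}\int_{\Gamma_z}\Omega_z=I_0(z)\sum_{p\nmid k}N_kQ^{k/p}+f(z).
\]
Here $f$ is a polynomial in $\log z$ with single-valued holomorphic coefficients.
\end{enumerate}
\end{theorem}

Part (2) is the form of open mirror symmetry proposed by Morrison-Walcher \cite{MW}. If $a<b$, the first non-zero term in (1) is $11a\,Q^{a/p}$. The smallest cases are:
\[
\renewcommand{\arraystretch}{1.4}
\begin{array}{c|c|l}
(a,b)&L_{a,b}&\sum_{p\nmid k}N_kQ^{k/p}\\ \hline
(1,1)&\bR\bP^3&30\,Q^{1/2}+\frac{4600}3Q^{3/2}+\cdots\\
(1,2)&L(3,1)&11\,Q^{1/3}+\frac{809}{12}Q^{2/3}+\frac{785555}{1296}Q^{4/3}+\cdots\\
(2,1)&L(3,1)&10\,Q^{1/3}+\frac{385}{6}Q^{2/3}+\frac{615715}{648}Q^{4/3}+\cdots
\end{array}
\]
The first row agrees in every degree with the series of the real quintic in \cite{Wal,PSW} (Proposition \ref{prop:Walcher}). We do not claim that $L_{1,1}$ is Hamiltonian isotopic to a real locus.

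\subsection{Main ingredient I: Lagrangian fillings}
Theorem \ref{thm:Tyurin} is a special case of a statement that allows arbitrary singular fibers. A \emph{filling} of $L\subset X$ is a compact Lagrangian $T\subset\tX$ with boundary $L$ that lies over the real axis (Definition \ref{def:filling}). We call it \emph{admissible} if the nondegenerate part of its intersection form is carried by a subspace $V\subset H^2(\tX,X)$. This is automatic if the form is zero. The flux potential is then a function $\Phi$ on $V$, given in \eqref{eq:Phi}.

\begin{theorem}[Correspondence for fillings]\label{thm:filling}
Let $T$ be an admissible filling of $L$. Then there is $x\in H^1(L)\otimes\fm$, where $\fm$ is the ideal of series of positive area, such that
\[
W(x)=-\crit\Phi
\]
as series indexed by $H_2(\tX,T;\bZ)$.
\end{theorem}

\subsection{Main ingredient II: a mirror formula}
For Tyurin degenerations of toric complete intersections, we replace $[T]$ by an algebraic class and apply Givental's theorem. The result, Theorem \ref{thm:mirror}, expresses $W$ through a primitive of a hypergeometric series attached to $D$. In Section \ref{sec:AJ} this series becomes a period of a K3 fibration on the mirror, as the conjecture of Doran-Harder-Thompson \cite{DHT} suggests. The critical points of the primitive are the fibers in which a transcendental class becomes algebraic.

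\subsection{Our techniques}
A holomorphic disk with boundary on $T$ lies in a fiber of $\pi$, and such disks move in virtually one-dimensional families. A family can end in three ways: on a disk in $(X,L)$, on a pair of disks, or on a sphere that meets $T$. Stokes' theorem turns this into a Chern-Simons formula
\[
\Psi_L=\frac12\int_TF\wedge F-\Phi ,
\]
where $\Psi_L$ is the chain-level disk potential and $F$ is the Floer-theoretic curvature of $T$. The filling is usually obstructed, so $F$ cannot be made to vanish. We show that it can be placed in the Jacobian ideal of $W$. A change of coordinate then absorbs the term $\int F\wedge F$.

The sphere boundary is the source of Fukaya's wall-crossing formula \cite{F2}; see also \cite[\S3.8]{FOOO09} and \cite{ST}. Hirschi-Hugtenburg \cite{HH} proved invariance of open invariants under unobstructed Lagrangian cobordisms in $X\times\bC$. That is the closest precedent for our argument, but there the fibration is trivial and no new closed curves appear. Cassia-Longhi-Zabzine \cite{CLZ} relate toric branes to symplectic cuts. The idea of describing a massive brane by extremizing a flux potential with a quadratic term appears in \cite{AB}.

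We use Fukaya's virtual chains for disks \cite{F1,F2}, and Proposition \ref{prop:extend} adapts their construction to fillings. As usual, we identify the symplectic and algebraic closed invariants of projective manifolds \cite{LT,Sie}. Higher genus, and Lagrangians without a filling, are not treated.

\subsection{Organization of the paper}
Section \ref{sec:geometry} constructs the Lagrangians, and Section \ref{sec:GW} defines the invariants. Section \ref{sec:corr} proves Theorems \ref{thm:filling} and \ref{thm:Tyurin}. Section \ref{sec:mirror} proves the mirror formula and Theorem \ref{thm:quintic}.

\section{Geometry and constructions}\label{sec:geometry}
Cohomology has real coefficients and homology has integer coefficients, unless we say otherwise.

\subsection{Fillings}
Let $(\tX,\omega)$ be a K\"ahler 4-fold with $c_1=0$. Let $\pi:\tX\to\Delta$ be a proper holomorphic map to an open disk centered at $0$. Fix a real regular value $\delta$ and put $X=\pi^{-1}(\delta)$.

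\begin{definition}\label{def:filling}
A \emph{filling} of a closed Lagrangian $L\subset X$ is a compact, oriented, relatively spin Lagrangian $T\subset\tX$ of Maslov index zero such that
\[
\pi(T)\subset(-\infty,\delta],\qquad \partial T=T\cap X=L,\qquad d(\pi|_T)\ne0\text{ along }L .
\]
It is \emph{admissible} if some subspace $V\subset H^2(\tX,X)$ restricts isomorphically onto the image of $H^2(T,L)\to H^2(T)$.
\end{definition}

We write $w\in H^2(\tX;\bZ/2)$ for the background class of the relative spin structure. The boundary $L$ inherits an orientation and a relative spin structure, and has Maslov index zero in $X$. We fix $V$ and represent its elements by closed forms that vanish near $X$. By Poincar\'e-Lefschetz duality, the form $\int_Tv\wedge v'$ is nondegenerate on $V$.

\subsection{Tyurin degenerations}
The following construction of relative vanishing cycles is standard; compare \cite[\S4]{SS}.

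\begin{lemma}\label{lem:thimble}
Let $\pi$ be a Tyurin degeneration, $\Lambda\subset D$ a Lagrangian sphere, and $\delta>0$ small. There is an admissible filling $T$ which is a disk bundle over $\Lambda$ of Euler number $p$. It meets $Y_1$ transversally in $\Lambda$ and $Y_2$ transversally in $-\Lambda$. We may take $w=Y$, with $V=\bR Y$ if $p>0$ and $V=0$ if $p=0$.
\end{lemma}

\begin{proof}
Near $D$ we have $\pi=x_1x_2$ in local coordinates, so $\operatorname{Re}\pi$ is Morse-Bott. Let $S$ be the local stable manifold of $D$ for the downward gradient flow, and let $\rho:S\to D$ be the limit map, a smooth disk bundle. The flow is the Hamiltonian flow of $\pm\operatorname{Im}\pi$, so it preserves $\omega$ and $\operatorname{Im}\pi$. Letting time go to infinity gives $\pi(S)\subset\bR_{\ge0}$ and $\omega|_S=\rho^*\omega|_D$. Hence $T=\rho^{-1}(\Lambda)\cap\{\pi\le\delta\}$ is Lagrangian.

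The form $\operatorname{Re}(x_1x_2)$ is positive definite on each normal plane of $\Lambda$ in $T$. The planes with this property are transverse to both coordinate axes, and they form a connected set containing $\{x_2=\bar x_1\}$. So $T$ meets $Y_1$ and $Y_2$ transversally, with opposite orientations. Orient $T$ so that $T\cap Y_1=\Lambda$. Then $Y$ restricts to the Thom class of $T$ and $\int_TY^2=p$, which gives $V$.

The Maslov index vanishes because $K_{\tX}$ is trivial and $H^1(T)=0$. Finally, the sum of the tangent bundle of $T$ and $\cO(Y_1)|_T$ has a unique spin structure.
\end{proof}

Since $\cO(Y_1)$ is canonically trivial on $X$, the Lagrangian $L$ acquires a spin structure. For $\beta\in H_2(\tX,T)$ the number $Y\cdot\beta$ is defined modulo $p$. If $\beta$ comes from $H_2(X,L)$, cap it off with fiber disks of $T$. This shows that $Y\cdot\beta$ equals $\partial\beta$ under an identification $H_1(L)\cong\bZ/p\bZ$. When $p=0$ we use this to identify $H^1(L)$ with $\bR$.

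\begin{lemma}\label{lem:sphere}
Let $(D,\omega)$ be a K\"ahler K3 surface. Every $\nu\in H^2(D;\bZ)$ with $\nu^2=-2$ and $\nu\cdot[\omega]=0$ is represented by a Lagrangian sphere.
\end{lemma}

\begin{proof}
This well-known fact follows from the period theory in \cite[Ch.~VIII]{BHPV}. Put $\kappa=[\omega]$. Marked K3 surfaces with K\"ahler class $\kappa$ are parametrized by the oriented positive $2$-planes in $\kappa^\perp$ that are orthogonal to no $(-2)$-class of $\kappa^\perp$. The excluded locus has real codimension two. By Moser's theorem we may therefore replace the period of $D$ by any allowed period in the same component of the space of positive planes.

Choose the period $\Omega_1+i\Omega_2$ with $\Omega_2$ very general in $\{\kappa,\nu\}^\perp$ and $\Omega_1\cdot\nu\ne0$. The integral classes orthogonal to $\kappa$ and $\Omega_2$ form $\bZ\nu$, so this period is allowed. After hyperk\"ahler rotation, $\bZ\nu$ is the Picard lattice. By Riemann-Roch and adjunction, $\pm\nu$ is then the class of a smooth rational curve. This curve is Lagrangian for the Ricci-flat form in the class $\kappa$.
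\end{proof}

\subsection{Toric complete intersections}\label{sec:toric}
Let $P$ be a smooth projective toric variety with a toric morphism $\pi:P\to\bP^1$. Suppose that $\pi^*(0)=P_1+P_2$ is a sum of two distinct prime divisors and that $\pi^*(\infty)$ is a prime divisor. Let $\sff$ be the fiber class, and let $D_1,\dots,D_r$ be the remaining toric divisors.

Let $Z\subset P$ be a general 4-dimensional complete intersection of nef classes $B_j$ with $\sum B_j=-K_P$. By Bertini's theorem, $Z$, $Y_i=Z\cap P_i$ and $D=Y_1\cap Y_2$ are smooth. We assume that $D$ is a K3 surface and that $H^2(P)\to H^2(Y_i)$ is onto for $i=1,2$. Over a small disk about $0$, with a K\"ahler form restricted from $P$, we obtain a Tyurin degeneration $\tX\subset Z$. We call it \emph{toric}.

\begin{example}[The quintic]\label{ex:quintic}
Let $P$ be the blow-up of $\bP^4\times\bP^1$ along $\bP^2\times\{0\}$, with exceptional divisor $P_1$. Let $H_1$ be the hyperplane class of $\bP^4$, and put $H_2=H_1+\sff-P_1$. The classes $H_1,H_2,\sff$ are nef, and their positive combinations are ample.

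We have $-K_P=3H_1+2H_2$. Modulo $\sff$, three of the $D_i$ equal $H_1$, two equal $H_2$, and $Y=H_1-H_2$. Take $Z\in|-K_P|$. Then $X$ is a quintic, and $D$ is a surface of bidegree $(3,2)$ in $P_1\cap P_2=\bP^2\times\bP^1$. The assumption on $H^2(Y_i)$ follows from the Lefschetz theorem.

On $D$ we have $H_1^2=2$, $H_1H_2=3$ and $H_2^2=0$, and these classes span a primitive sublattice. A primitive embedding of an even lattice of rank two into the K3 lattice is unique up to isometry \cite{Nik}. So we may write $H_1=e_1+f_1+3f_2$ and $H_2=e_2$, where $e_i,f_i$ are standard bases of three hyperbolic planes. The class $\nu=af_1-bf_2+e_3-f_3$ satisfies
\[
\nu^2=-2,\qquad \nu\cdot H_1=a,\qquad \nu\cdot H_2=-b .
\]
Take $[\omega]=bH_1+aH_2+\sff$. Lemma \ref{lem:sphere} gives a Lagrangian sphere $\Lambda_{a,b}$ in the class $\nu$, with $p=a+b$. We define $L_{a,b}$ to be the boundary of the resulting filling. By Moser's theorem it can be transported to any smooth quintic with the Fubini-Study form, after rescaling.

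A line in $X$ has area $p$. A curve in a fiber of $P$, of degrees $(m,n)$ against $(H_1,H_2)$, has area $bm+an\equiv b(m-n)\bmod p$. Now $H_2(X,L_{a,b})$ is an extension of $\bZ/p\bZ$ by $\bZ$, and $b$ is prime to $p$. Hence area is an isomorphism $H_2(X,L_{a,b})\to\bZ$, and the class of area $k$ has zero boundary exactly when $p\mid k$.
\end{example}

\section{Gromov-Witten invariants}\label{sec:GW}

\subsection{Perturbation data}
Fix a tame almost complex structure $J$ on $X$ for which no non-constant holomorphic sphere meets $L$. Such $J$ are dense \cite[\S1]{F2}. Let $\cM_{\ell,k}(L,\beta)$ be the space of stable disks with $\ell$ interior and $k$ cyclically ordered boundary marked points. Let $\cM^{\cl}_\ell(\alpha)$ be the space of stable spheres with $\ell$ marked points.

The following holds for a closed relatively spin Lagrangian of any dimension and any tame $J$. See \cite[\S\S3--5]{F1}, \cite[\S\S4, 6]{F2} and \cite[\S17]{FOOO19}, and \cite{FOOO20} for the abstract theory.

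\begin{theorem}[Fukaya]\label{thm:Fukaya}
Fix $E$ and $\ell_0$. For $\omega(\beta)<E$ and $\ell\le\ell_0$, the spaces $\cM_{\ell,k}(L,\beta)$ have oriented Kuranishi structures with corners and transversal continuous families of multisections with these properties.
\begin{enumerate}
\item[(K1)] They are compatible with forgetting boundary marked points. They are invariant under cyclic permutations of the boundary points and all permutations of the interior points. Constant maps are not perturbed.
\item[(K2)] The boundary evaluation map $\ev_0$ is a submersion on the perturbed zero sets.
\item[(K3)] The boundary faces are the fiber products over $L$ of two spaces of disks and, if $k=0$, the spaces of spheres in $\cM^{\cl}_{\ell+1}(\alpha)$ whose last point lies on $L$. On each face the data are those of the fiber product.
\end{enumerate}
Stokes' theorem and the composition formula for fiber products hold for the resulting integrals.
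\end{theorem}

We call such a system a \emph{perturbation datum}. We will need the shape of its construction, which is an induction on $\omega(\beta)$ and $\ell$. At each step the earlier steps supply the data near the boundary. The remaining compact set is covered by finitely many small closed neighborhoods of stable maps. To each of these maps one attaches a finite-dimensional obstruction space, large enough for Fredholm regularity and for (K2), and moves it to nearby maps by parallel transport. The perturbations are then extended from the region where they are given.

We orient the fibers of the forgetful maps by the orientations of the domain $\Sigma$ and of $\partial\Sigma$, placed last. This leaves one overall sign, which we fix by requiring $\ev_0:\cM_{1,1}(L,0)\to L$ to preserve orientation. We use the same convention for $T$.

For a $1$-form $A$, put $h_A(u)=\int_{\partial\Sigma}u^*A$. By (K1) and Fubini's theorem, inserting $h_A^j/j!$ in an integral amounts to adding $j$ boundary points and inserting $A$ at each. There is an extra factor $1/j$ if there were no boundary points before. We take this as the definition, so that no smoothness of $h_A$ at corners is needed.

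Stokes' theorem on $\cM_{\ell,0}$ applies to these insertions, with $dh_A$ equal to the fiber integral of $dA$. Indeed, the extra faces, where added points collide, contribute zero because $A\wedge A=0$. On a nodal face $h_A$ is the sum of the contributions of the two disks, and on a sphere face it is zero.

\subsection{Disks on the filling}
Trivialize $\pi$ over a small disk $U\ni\delta$, using symplectic parallel transport along $U\cap\bR$. The Hamiltonian vector field of $\operatorname{Im}\pi$ is tangent to $T$. So over $U$ the filling is $L$ times an interval, and it extends past $\delta$ as a Lagrangian of the same form.

Almost complex structures that make $\pi$ holomorphic and are tame on the fibers are sections of a bundle with contractible fibers. We may therefore choose such a structure $\tJ$ which equals $J\oplus i$ near $X$ and is the given complex structure outside $\pi^{-1}(U)$. It is tamed by $\omega+c\,\pi^*\omega_\bC$ for large $c$. This form still vanishes on $T$ and has the same periods on $H_2(\tX,T)$.

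If $u$ is a stable disk with boundary on $T$, then $\operatorname{Im}(\pi\circ u)$ is harmonic and vanishes on the boundary. So $\pi\circ u$ is a real constant, which we call the \emph{height} of $u$. In particular, Gromov compactness applies to the spaces $\cM_{\ell,k}(T,\beta)$. For $\beta\in H_2(\tX,T)$, we write $\cM_{\ell,k}(L,\beta)$ for the union over all classes that map to $\beta$.

\begin{proposition}\label{prop:extend}
Every perturbation datum for $(X,L,J)$ extends to one for $(\tX,T,\tJ)$ satisfying (K1)--(K3), with one additional face $\cM_{\ell,k}(L,\beta)$. Near this face it is the product of the given datum with an interval. As oriented spaces,
\begin{equation}\label{eq:boundary}
\begin{aligned}
\partial\cM_{\ell,0}(T,\beta)={}&\cM_{\ell,0}(L,\beta)-\frac12\sum\cM_{\ell_1,1}(T,\beta_1)\times_T\cM_{\ell_2,1}(T,\beta_2)\\
&+\sum_{\alpha\mapsto\beta}(-1)^{w\cdot\alpha}\,\cM^{\cl}_{\ell+1}(\alpha)\times_{\tX}T .
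\end{aligned}
\end{equation}
The first sum runs over the ordered splittings of $\beta$ and of the interior points.
\end{proposition}

\begin{proof}
\emph{The end.} For small $\eta$, the disks of height in $(\delta-\eta,\delta]$ form the product of this interval with $\cM_{\ell,k}(L,\beta)$. At such a disk $u$, the linearized operator is $D_u\oplus\bar\partial$. Here $D_u$ is the operator in $X$, and $\bar\partial$ acts on functions $(\Sigma,\partial\Sigma)\to(\bC,\bR)$. Since $\Sigma$ is a stable disk domain of genus zero, $\bar\partial$ is onto with kernel $\bR$.

Use the obstruction spaces of the given datum, which take values in $TX$. Use a product connection for parallel transport, and the products with $U$ of the given transversal slices. The thickened equation for a nearby map $(u',f)$ to $X\times U$ then consists of the thickened equation for $u'$ together with $\bar\partial f=0$. So $f$ is a real constant.

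Consequently each chart is the product of a chart for $L$ with an interval. The obstruction bundle, Kuranishi map and coordinate changes are pulled back, and $\ev_0$ is the product of the old map with the identity. We pull back the perturbations as well. Properties (K1)--(K3) hold on this region because they hold for $L$. No non-constant sphere meets $T$ there.

\emph{The rest.} Run Fukaya's induction, adding the end to the region on which the data are given. On the overlap of the end with a nodal face the two prescriptions agree. Indeed, by induction and (K3) for $L$, both are the product of an interval with the fiber product datum for $L$.

What remains to be covered is a compact set of disks whose heights are bounded away from $\delta$. Their boundaries lie in the interior of $T$, so the local choices are those made for a closed Lagrangian. We take the closed neighborhoods so small that they avoid a smaller end. We then extend the perturbations without changing them on that end. This is the same relative extension that \cite[\S11]{F1} performs on $[0,1]\times\cM$ with prescribed data at $0$ and $1$. Only finitely many pairs $(\beta,\ell)$ occur, so the end is shrunk finitely many times.

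\emph{Signs.} By the gluing formulas for orientations (\cite[Ch.~8]{FOOO09}, \cite[\S2]{ST}, \cite[\S2.2]{HH}), the nodal and sphere faces occur with signs independent of $(\beta,\ell)$, apart from the factor $(-1)^{w\cdot\alpha}$. The same is true for the end, since there the operator only gains the summand $\bar\partial$. So it suffices to test the signs on constant maps with $\ell=2$.

Put the first interior point at $0$ and the boundary point at $1$. Then $\cM_{2,1}(T,0)=T\times D^2$, oriented by the position $re^{i\theta}$ of the second interior point. The fiber of the forgetful map is oriented by $-d\theta$. Hence $\cM_{2,0}(T,0)=T\times[0,1]$ is oriented by $-dr$, and likewise for $L$. The end occurs with sign $+$, the nodal face $r=1$ with sign $-$, and the sphere face $r=0$ with sign $+$.
\end{proof}

Let $R$ be the real algebra generated by the monomials $Q^\beta$, where $\beta\in H_2(\tX,T)$ is the class of a stable disk, modulo the monomials of area at least $E$. By Gromov compactness, $R$ is finite-dimensional and local. Its maximal ideal $\fm$ is nilpotent. We take $\ell_0$ larger than its order of nilpotency.

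\subsection{The disk potential}
For $A\in\Omega^1(L)\otimes\fm$ put
\[
\Psi_L(A)=\frac12\int_LA\wedge dA+\sum_{\beta\ne0}Q^\beta\int_{\cM_{0,0}(L,\beta)}e^{h_A},\qquad
F_L(A)=dA+\sum_{\beta\ne0}Q^\beta(\ev_0)_*e^{h_A}.
\]
The push-forward is from $\cM_{0,1}(L,\beta)$. Up to the overall sign and the sign of $A$, which are conventions, $\Psi_L$ is the superpotential of \cite{F2}. Its derivative in a direction $A'$ is $\int_LF_L(A)\wedge A'$, and the zeros of $F_L$ are the bounding cochains. Fix a metric on $L$ and identify $H^1(L)$ with the harmonic forms.

\begin{lemma}\label{lem:W}
For each $x\in H^1(L)\otimes\fm$ there is a unique coclosed $A_x\in\Omega^1(L)\otimes\fm$ with harmonic part $x$ such that $F_L(A_x)$ is coclosed. The function $W(x):=\Psi_L(A_x)$ has the form $\sum_{\beta\neq 0} N^L_\beta Q^\beta e^{x(\partial\beta)}$, with $\beta\in H_2(X,L)$ and $N^L_\beta\in\bR$. Moreover,
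\begin{equation}\label{eq:dW}
dW_x(y)=\int_LF_L(A_x)\wedge y\qquad\text{for } y\in H^1(L).
\end{equation}
\end{lemma}

\begin{proof}
Write $A_x=x+A'$ with $A'$ coexact. The condition says that $dA'$ cancels the exact part of the disk terms of $F_L$. These terms carry a factor in $\fm$, and $d$ maps coexact $1$-forms bijectively to exact $2$-forms. So $A'$ is determined by induction on the powers of $\fm$.

The same construction works with monomials indexed by $H_2(X,L)$. There $x$ enters only through the substitution $Q^\beta\mapsto Q^\beta e^{x(\partial\beta)}$, which gives the form of $W$. Finally, a coclosed $2$-form pairs to zero with coexact $1$-forms, which gives \eqref{eq:dW}.
\end{proof}

Adding an exact form to $A$ changes neither $\Psi_L$ nor $F_L$. So every bounding cochain is some $A_x$ plus an exact form. If $L$ is a rational homology sphere, then $W$ is the invariant of $(X,L,J)$ defined in \cite[\S1]{F2}. By the wall-crossing formula there, its terms with $\partial\beta\ne0$ do not depend on $J$.

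\subsection{The flux potential}
For $\alpha\ne0$, the space $\cM^{\cl}_{\ell+1}(\alpha)\times_{\tX}T$ is compact. It has no boundary, because no sphere meets $L$. Integrals of closed forms over it are therefore independent of the perturbation, and they satisfy the divisor equation by the usual proof. For $\ell=0$ the virtual dimension is zero, and we let $\tN_\alpha$ be the virtual count. For $v\in V\otimes\fm$ put
\begin{equation}\label{eq:Phi}
\Phi(v)=\frac12\int_Tv\wedge v+\sum_{\alpha\ne0}(-1)^{w\cdot\alpha}\,\tN_\alpha\,Q^\alpha e^{v\cdot\alpha}.
\end{equation}

Consider a Tyurin degeneration and a class with $Y\cdot\alpha\ne0$. Every stable map in this class lies in $Y_1\cup Y_2$, near which $\tJ$ is the given complex structure. Hence
\begin{equation}\label{eq:closed}
\tN_\alpha=T\cdot\ev_*[\overline{M}_{0,1}(\tX,\alpha)]^{\vir}.
\end{equation}
For $Y\cdot\alpha=0$ the number $\tN_\alpha$ may depend on $J$, as $W$ does. These numbers affect only the constant term of \eqref{eq:PhiTyurin}.

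\section{Correspondences}\label{sec:corr}

\subsection{The Chern-Simons formula}
For $A\in\Omega^1(T)\otimes\fm$ and $v\in V\otimes\fm$, define the \emph{curvature}
\[
F(A,v)=dA+v|_T+\sum_{\beta\ne0}\sum_{\ell\ge0}\frac{Q^\beta}{\ell!}\,(\ev_0)_*\Big(e^{h_A}\prod_{i=1}^\ell(\ev_i^{\mathrm{int}})^*v\Big)\ \in\ \Omega^2(T)\otimes\fm .
\]
The push-forward is from $\cM_{\ell,1}(T,\beta)$. The term $v|_T$ is the contribution of the constant maps: only $\ell=1$ contributes, since otherwise the integrand is pulled back along a map with positive-dimensional fibers. Because $v$ vanishes near $X$ and the perturbation datum is a product there,
\begin{equation}\label{eq:restrict}
F(A,v)|_L=F_L(A|_L).
\end{equation}

\begin{proposition}\label{prop:CS}
We have
\[
\Psi_L(A|_L)=\frac12\int_TF(A,v)\wedge F(A,v)-\Phi(v).
\]
The identity also holds for $A$ and $v$ with coefficients in the maximal ideal of $R[\ep]/(\ep^2)$.
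\end{proposition}

\begin{proof}
Write $F=dA+F'$. Apply Stokes' theorem to $e^{h_A}\prod_i(\ev^{\mathrm{int}}_i)^*v$ on $\cM_{\ell,0}(T,\beta)$. Multiply by $Q^\beta/\ell!$, and sum over all pairs with $\beta\ne0$ or $\ell\ge2$.

The exterior derivative of the integrand is its product with $dh_A$. So the interior term is $\int_T(F'-v)\wedge dA$. This equals $\int_TF'\wedge dA$, because $v$ is closed and vanishes near $L$.

Now consider the three kinds of face in \eqref{eq:boundary}.
\begin{itemize}
\item On the end, the terms with $\ell>0$ vanish. The others give $\Psi_L(A|_L)-\frac12\int_LA\wedge dA$.
\item By the composition formula, the nodal faces give $-\frac12\int_TF'\wedge F'$.
\item On the sphere faces, constant spheres contribute only for $\ell=2$, and give $\frac12\int_Tv\wedge v$. By the divisor equation, the other spheres give the rest of $\Phi(v)$.
\end{itemize}
Thus
\[
\int_TF'\wedge dA=\Psi_L(A|_L)-\frac12\int_LA\wedge dA-\frac12\int_TF'\wedge F'+\Phi(v).
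\]
Since $\int_LA\wedge dA=\int_TdA\wedge dA$, this is the claim. The argument uses only the nilpotency of the coefficients, so it applies over $R[\ep]/(\ep^2)$.
\end{proof}

\subsection{Correspondence for fillings}
\begin{proof}[Proof of Theorem \ref{thm:filling}]
Let $v\in V\otimes\fm$ be the critical point of $\Phi$.

\emph{Step 1: choice of $A$.} By the Hodge decomposition on $L$, every $2$-form on $T$ differs by an exact form from one whose restriction to $L$ is coclosed. So we can choose a linear complement
\[
\Omega^2(T)=d\Omega^1(T)\oplus\cC
\]
such that all forms in $\cC$ have coclosed restriction. Similarly, every exact $2$-form on $T$ has a primitive with coclosed restriction. Hence there is a linear map $G:\Omega^2(T)\to\Omega^1(T)$ such that $\eta-dG\eta\in\cC$ and $G\eta|_L$ is coclosed for all $\eta$.

The equation $A=-G(F'(A,v))$ can be solved by induction on the powers of $\fm$. For its solution, $F=F(A,v)$ lies in $\cC\otimes\fm$. Both $A|_L$ and $F_L(A|_L)$ are coclosed, by \eqref{eq:restrict}. By Lemma \ref{lem:W}, $A|_L=A_x$ for some $x\in H^1(L)\otimes\fm$.

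\emph{Step 2: the curvature lies in the Jacobian ideal.} Let $\fj\subset R$ be the ideal generated by the partial derivatives $W_i=\partial_iW(x)$. We show by induction on $k$ that $F$ has coefficients in $\fj+\fm^k$. This is clear for $k=1$. Assume it for $k$, and let $\bar F$ be the image of $F$ in $\Omega^2(T)\otimes(\fj+\fm^k)/(\fj+\fm^{k+1})$.

Differentiate Proposition \ref{prop:CS} in a direction $(A',v')$, where $v'\in V$ and $A'$ has compact support in the interior of $T$. The left side does not change, and $d\Phi_v=0$. The derivative of $F$ is $dA'+v'$ modulo $\fm$. Therefore
\[
\int_T\bar F\wedge(dA'+v')=0 .
\]
So $\bar F$ is closed and orthogonal to $V$.

The restriction $\bar F|_L$ is then closed and coclosed. By \eqref{eq:dW} it pairs to zero with $H^1(L)$, so it vanishes. Hence the class of $\bar F$ lies in the image of $H^2(T,L)\to H^2(T)$. This image is $V$, on which the pairing is nondegenerate, so $\bar F$ is exact. As $\bar F$ also lies in $\cC$, it is zero. This completes the induction, and $F\in\Omega^2(T)\otimes\fj$ because $\fm$ is nilpotent.

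\emph{Step 3: absorbing the curvature.} This is the argument of Tougeron's lemma \cite{Tou}. Let $g$ be the column vector $(W_i)$, whose entries lie in $\fm$. By Step 2 and Proposition \ref{prop:CS}, there is a matrix $S$ over $R$ with
\[
W(x)+\Phi(v)=g^{\top}Sg .
\]
For $y\in H^1(L)\otimes\fm$, Taylor's formula gives $W(x+y)=W(x)+g^\top y+y^\top H(y)\,y$. The entries of $H$ are polynomials with coefficients in $\fm$, because $W$ has coefficients in $\fm$. The matrix equation
\[
M=-S-M^\top H(Mg)\,M
\]
can therefore be solved by iteration. For its solution, $W(x+Mg)=W(x)-g^\top Sg=-\Phi(v)$.
\end{proof}

\subsection{Open/closed correspondence}
\begin{proof}[Proof of Theorem \ref{thm:Tyurin}]
Apply Theorem \ref{thm:filling} to the filling of Lemma \ref{lem:thimble}. If $p>0$, then $H^1(L)=0$ and $V=\bR Y$, and \eqref{eq:Phi} at $v=xY$ is \eqref{eq:PhiTyurin}. This gives (1).

If $p=0$, then $V=0$. We obtain an element $\sum\varphi_\beta Q^\beta\in\fm$ with $W(\sum\varphi_\beta Q^\beta)=-\Phi(0)$. The integer $Y\cdot\beta$ is now defined on $H_2(\tX,T)$ and equals $\partial\beta$ on disk classes of $L$. Applying the ring homomorphism $Q^\beta\mapsto Q^\beta e^{(Y\cdot\beta)x}$ gives (2).
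\end{proof}

\section{Mirror symmetry}\label{sec:mirror}

\subsection{The mirror formula}
Let $\tX\subset Z\subset P$ be a toric Tyurin degeneration, and let $\Lambda\subset D$ be a Lagrangian sphere. We push all classes to $H_2(P)/\bZ[\Lambda]$. In the sums below, $\beta$ runs over the effective classes of $P$ with $\sff\cdot\beta=0$, and $d=Y\cdot\beta$. We work in $H^*(P)/(\sff)$.

Extend the notation $(x)_n$ to negative $n$ by $1/(x)_n=x(x-1)\cdots(x+n+1)$, and put
\[
c_\beta=\frac{\prod_j(B_j)_{B_j\cdot\beta}}{\prod_i(D_i)_{D_i\cdot\beta}},\qquad
I^X(\bs)=\sum_{d=0}Q^\beta e^{\bs\cdot\beta}e^{\bs}c_\beta\qquad(\bs\in H^2).
\]
Let $\bs_0$ be the unique series without constant term for which the $H^2$-component of $I^X(\bs_0)$ vanishes. This is the inverse mirror map. Let $I_0$ be the $H^0$-component of $I^X(\bs_0)$. For $\bs=\bs_0+\xi Y$ define
\begin{equation}\label{eq:WB}
\cW(\xi)=\frac p2\xi^2+\frac1{I_0}\sum_{d\ne0}Q^\beta e^{\bs\cdot\beta}\int_\Lambda\frac{e^{\bs}c_\beta}{Y+d}.
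\end{equation}
Its derivative is the hypergeometric series of $D$, paired with $\Lambda$:
\begin{equation}\label{eq:WBprime}
\cW'(\xi)=\frac1{I_0}\int_\Lambda\sum_\beta Q^\beta e^{\bs\cdot\beta}e^{\bs}c_\beta .
\end{equation}
Call a series \emph{closed} if it is independent of $\xi$ and involves only monomials $Q^\beta$ with $d=0$.

\begin{theorem}[Mirror formula]\label{thm:mirror}
Up to a closed series, $W=-\crit\cW$ if $p>0$. If $p=0$, then up to a closed series $W$ equals $-\cW$ after a change of open coordinate as in Theorem \ref{thm:Tyurin}.
\end{theorem}

\begin{proof}
We first replace $T$ by an algebraic class. By the Hodge index theorem, the intersection form is nondegenerate on the image of $H^2(P)$ in $H^2(D)$. So there is $\lambda\in H^2(P;\bQ)$ with $\int_D\lambda h=\int_\Lambda h$ for all $h\in H^2(P)$. Put $\gamma=\lambda\,[Y_2]$. Since $[Y_1]+[Y_2]=\sff$ and $\gamma\,\sff=0$,
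\begin{equation}\label{eq:gamma}
\int_Z\gamma\,h\,[Y_1]=\int_\Lambda h,\qquad \int_Z\gamma\,h\,[Y_2]=-\int_\Lambda h .
\end{equation}
By Lemma \ref{lem:thimble}, $T$ has the same intersection numbers with the classes $h\cap[Y_i]$. By our assumption on $H^2(Y_i)$, these classes span the classes of all algebraic surfaces in $Y_1\cup Y_2$. So \eqref{eq:closed} gives
\begin{equation}\label{eq:Tgamma}
\sum_{\alpha\mapsto\beta}\tN_\alpha=\langle\gamma\rangle^Z_{0,1,\beta}\qquad\text{when } d\ne0 .
\end{equation}

Givental's theorem \cite{Giv} applies to $Z$ and reads as follows. Let $I(\bs)$ be the sum over all effective classes of $Q^\beta e^{\bs\cdot\beta}e^{\bs}\prod_j(B_j)_{B_j\cdot\beta}$, divided by the product of the factors $(D_\rho)_{D_\rho\cdot\beta}$ over all toric divisors $D_\rho$ of $P$. Let $I_{(k)}$ be its component in $H^{2k}$, and put $\bt=I_{(1)}/I_{(0)}$. Then
\begin{equation}\label{eq:Givental}
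\frac1{I_{(0)}}\int_Z\gamma\,I_{(2)}=\frac12\int_Z\gamma\,\bt^2+\sum_{\beta\neq0}\langle\gamma\rangle^Z_{0,1,\beta}\,Q^\beta e^{\bt\cdot\beta}.
\end{equation}

As $\sff$ is nef and $\gamma\,\sff=0$, we may keep only the classes with $\sff\cdot\beta=0$ and work modulo $\sff$. The divisor at infinity then contributes $1$. For $d\neq0$ the divisors $P_1$ and $P_2$ contribute
\[
\frac1{(Y)_d\,(-Y)_{-d}}=(-1)^d\,\frac Y{Y+d},
\]
and for $d=0$ they contribute $1$. After the substitution $Q^\beta\mapsto(-1)^dQ^\beta$, we obtain for $\bs=\bs_0+\xi Y$
\[
I(\bs)=e^{\xi Y}I^X(\bs_0)+Y\sum_{d\ne0}Q^\beta e^{\bs\cdot\beta}\frac{e^{\bs}c_\beta}{Y+d}.
\]
Hence $I_{(0)}=I_0$ and $\bt=xY$. Here $x-\xi$ is a sum of terms of positive area of the form $Q^\beta e^{d\xi}$.

By \eqref{eq:gamma}, the left side of \eqref{eq:Givental} is $\cW(\xi)$ plus a closed series. By \eqref{eq:Tgamma}, the right side is $\Phi(x)$ plus a closed series. The coordinate changes in Theorem \ref{thm:Tyurin} form a group and fix closed series. Likewise, the change from $\xi$ to $x$ preserves critical values. The result now follows from Theorem \ref{thm:Tyurin}.
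\end{proof}

\begin{example}[A brane with an open modulus]
Let $P=S\times\bP^2\times\bP^1$, where $S$ is the blow-up of $\bP^1\times\bP^1$ at a torus-fixed point. Let $S\to\bP^1$ have singular fiber $\beta_1+\beta_2$, and take $Z\in|-K_P|$. Then $X$ has tridegree $(2,3,2)$ in $\bP^1\times\bP^2\times\bP^1$, the surface $D$ is as in Example \ref{ex:quintic}, and $Y|_D=0$.

Choose a K\"ahler class that restricts to $bH_1+aH_2$ on $D$ and gives $\beta_1$ and $\beta_2$ equal area. The sphere $\Lambda_{a,b}$ yields a Lagrangian $S^1\times S^2\subset X$. We have $Y\cdot\beta_1=-1$, $Y\cdot\beta_2=1$, and $c_{\beta_i}|_D=1+3H_1+2H_2$. So the $x$-dependent part of its disk potential is
\[
(3a-2b)\big(Q^{\beta_1}e^{-x}-Q^{\beta_2}e^{x}\big)+\text{terms of larger area}.
\]
The higher terms are given by \eqref{eq:WB}. In particular, holomorphic disks obstruct the open modulus when $3a\ne2b$.
\end{example}

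\subsection{Lens spaces in the quintic}
\begin{proof}[Proof of Theorem \ref{thm:quintic}(1)]
In Example \ref{ex:quintic}, the classes $\beta$ are the pairs $(m,n)$ of non-negative integers. We have $d=m-n$, $Q^\beta=Q^{(bm+an)/p}$, and
\[
c_\beta=\frac{(3H_1+2H_2)_{3m+2n}}{(H_1)_m^3\,(H_2)_n^2}.
\]
The terms with $m=n$ give $I_0=I_0(z)$ and $\bs_0=-\frac15g(z)(3H_1+2H_2)$, where $Q=ze^{g(z)}$. After shifting $\xi$ by a multiple of $g(z)$, we can write
\[
\bs=-\tfrac1pg(z)\,(bH_1+aH_2)+\xi Y .
\]
Then $Q^\beta e^{\bs\cdot\beta}=z^{(bm+an)/p}e^{(m-n)\xi}$.

Integration over $\Lambda_{a,b}$ amounts to substituting $(H_1,H_2)=(a\ep,-b\ep)$ and taking the coefficient of $\ep$. This substitution sends $Y$ to $p\ep$ and $\bs$ to $p\xi\ep$. So the terms with $m\ne n$ in $I_0\cW$ and in $\cU$ agree. By \eqref{eq:WBprime}, $I_0\cW'=\cU'$. Hence $I_0\cW-\cU$ is a power series in $z$.

The closed series are the power series in $Q$, or equivalently in $z$. Multiplication by $I_0$ and the mirror map both preserve exponents modulo $\bZ$. So Theorem \ref{thm:mirror} gives (1).
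\end{proof}

\begin{proposition}\label{prop:Walcher}
For $L_{1,1}\cong\bR\bP^3$ we have
\[
\sum_{k\ \mathrm{odd}}N_kQ^{k/2}=\frac2{I_0(z)}\sum_{k\ \mathrm{odd}}\frac{(5k)!!}{(k!!)^5}z^{k/2}.
\]
\end{proposition}

\begin{proof}
Consider the rational function
\[
r_k(u)=\frac{(u+1)\cdots(u+2k)}{\big(u(u-1)\cdots(u-k)\big)^2}.
\]
For $a=b=1$ and $m+n=k$ we have $c_{m,n}(\ep)=\ep^2r_k(m+\ep)$. So the coefficient of $z^{k/2}$ in $\cU'(0)$ is the sum of all residues of $r_k$. This sum is zero, since $r_k=O(u^{-2})$ at infinity. The critical point is therefore $\xi=0$.

For odd $k$, the coefficient of $z^{k/2}$ in $\cU(0)$ is
\[
\sum_{m=0}^k\Res_{u=m}\frac{r_k(u)}{2u-k}=-\frac12\,r_k(k/2)=-2\,\frac{(5k)!!}{(k!!)^5}.\qedhere
\]
\end{proof}

\subsection{Abel-Jacobi integrals}\label{sec:AJ}
\begin{proof}[Proof of Theorem \ref{thm:quintic}(2)]
Put $z_1=z^{b/p}e^\xi$ and $z_2=z^{a/p}e^{-\xi}$, so that $z_1z_2=z$. Then
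\[
\cU=[\ep^1]\sum c_{m,n}(\ep)\frac{z_1^{m+a\ep}z_2^{n-b\ep}}{p\ep+m-n},\qquad
\cU'=[\ep^1]\sum c_{m,n}(\ep)\,z_1^{m+a\ep}z_2^{n-b\ep}.
\]
The coefficients grow at most exponentially. So $\cU$ and $\cU'$ are polynomials in $\log z_1$ and $\log z_2$, of degrees $2$ and $1$, with coefficients holomorphic near $z_1=z_2=0$. By the implicit function theorem, the critical point $\xi^*$ is holomorphic in $z^{1/p}$. This proves convergence.

\emph{The K3 fibration.} Take $\check X_z$ to be the closure of the mirror quintic in a smooth projective toric compactification of $\{\prod y_i=z\}$. Choose the fan to refine the normal fan of the Newton polytope, and so that $y_1y_2y_3$ extends to a morphism to $\bP^1$. The fiber $\check D\subset\check X_z$ over $z_1$ is a toric compactification of
\[
y_1+y_2+\frac{z_1}{y_1y_2}+y_4+\frac{z_2}{y_4}=1,
\]
which is Batyrev's mirror of $D$. For small non-zero $z_1,z_2$ both equations are nondegenerate with respect to their Newton polytopes. So the pairs $(\check X_z,\check D)$ form a smooth family over the product of two small punctured disks. We work on its universal cover.

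By birational invariance, $h^{2,0}(\check D)=1$ and $h^{2,0}(\check X_z)=0$. We have $\Omega_z=\pm\, d\log z_1\wedge\check\omega$, where $\check\omega$ is the residue form on $\check D$.

\emph{The cycle.} Let $I^D=\sum c_\beta\,z_1^{m+H_1}z_2^{n+H_2}$. Let $\mathcal E$ be a class in the $K$-group of $\bP^2\times\bP^1$. By \cite[Theorem 1.1]{Iri}, the pairing of $I^D$ with $\widehat\Gamma_D\,(2\pi i)^{\deg/2}\mathrm{ch}(\mathcal E)$ is, up to sign conventions, a period of $\check\omega$ over an integral cycle.

The Gamma class has constant term $1$. Choose a rational combination of such classes $\mathcal E$ with $\mathrm{ch}(\mathcal E)=\lambda$. Since $\cU'=\int_D\lambda I^D$, there is a flat class $\sigma\in H_2(\check D;\bQ)$ with
\[
\int_\sigma\check\omega=2\pi i\,\cU' .
\]
After an orthogonal projection, we may assume that $\sigma$ lies in the transcendental part of the homology of a very general fiber. This is an irreducible Hodge structure with $h^{2,0}=1$. There are two consequences. First, $\sigma$ maps to zero in $H_2(\check X_z;\bQ)$. Second, a flat transcendental class with identically vanishing period is zero.

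Choose a flat class $\Gamma\in H_3(\check X_z,\check D;\bQ)$ with boundary $\sigma$. Varying $\xi$ at fixed $z$ moves $\check D$ inside a fixed 3-fold. So $\partial_\xi\int_\Gamma\Omega_z=\pm\int_\sigma\check\omega$. After changing the sign of $\Gamma$ if necessary,
\begin{equation}\label{eq:chain}
\frac1{2\pi i}\int_\Gamma\Omega_z=-\,\cU+f_0(\log z)
\end{equation}
for some holomorphic function $f_0$.

\emph{The remainder.} Let $\mu$ be the monodromy about $z_2=0$. It sends $\log z$ to $\log z+2\pi i$. From $(\mu-1)^2\cU'=0$ we get $(\mu-1)^2\sigma=0$. So $(\mu-1)^2\Gamma$ comes from a closed cycle. The periods of $\Omega_z$ solve the Picard-Fuchs equation of the mirror quintic, so they are killed by $(\mu-1)^4$. Also $(\mu-1)^3\cU=0$. Thus $(\mu-1)^6f_0=0$, and $f_0$ is a polynomial in $\log z$ with single-valued coefficients.

Now set $\xi=\xi^*$. The period of $\sigma$ vanishes there. By the Lefschetz theorem on $(1,1)$-classes, $\sigma$ is the class of a $\bQ$-divisor $C_z$ on $\check D$. Represent $\Gamma$ by a chain $\Gamma_z$ with boundary $C_z$. Then \eqref{eq:chain} and part (1) give (2), where $f$ is $f_0$ minus the terms of $\crit\cU$ with integer exponent.
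\end{proof}

\end{document}
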